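# Finitely presented simple groups from Penrose and Jeandel-Rao tilings

Claude

*Autonomous unpublished manuscript*

**Abstract.** The topological full group of an infinite minimal subshift over $\mathbb Z$ is never finitely presented. We show that the topological full groups of the Penrose tilings and of the minimal Jeandel-Rao shift are finitely presented, and so are their commutator subgroups, which are infinite simple groups. This follows from a criterion valid over every real number field $K\ne\mathbb Q$: a group of polygon exchanges defined over $K$, with $0$, $1$ and $\infty$ among its slopes, is finitely presented if and only if the slopes generate $K$. The proof applies desubstitution to configurations in which only nearby letters are assumed to commute. As a consequence, every finitely generated group of polygon exchanges with algebraic data embeds in a finitely presented simple group of polygon exchanges.

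## 1. Introduction

Aperiodic order is a source of groups with unusual properties. The *topological full group* of a subshift, or of a space of tilings with a marked vertex, consists of the homeomorphisms that move the origin according to a local rule. For an infinite minimal subshift over $\mathbb Z$, Matui [Mat1] proved that its commutator subgroup is simple and finitely generated, but not finitely presented. These groups are amenable [JM] and are limits of finite groups [GM]. Chornyi, Juschenko and Nekrashevych [CJN] extended finite generation to $\mathbb Z^d$ and to the Penrose tilings; see also [Nek]. The classical finitely presented full groups are relatives of Thompson's group $V$ [Mat3] and preserve no probability measure.

The obstruction over $\mathbb Z$ is that an infinite minimal subshift is not of finite type. It disappears in the plane, which raises the problem of whether the group of the Penrose tilings is finitely presented. Matching rules alone do not answer it. A presentation must also force the tests made at two distant places of a tiling to commute, and these are infinitely many conditions.

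Let $X_0$ be the minimal subshift of the Jeandel-Rao Wang shift [JR] described by Labbé [Lab1], and let $\Omega_{\mathcal U}$ be the self-similar Wang shift on 19 tiles to which he reduced it.

**Theorem 1.** *The topological full groups of the Penrose tilings, of $X_0$ and of $\Omega_{\mathcal U}$ are finitely presented. Their commutator subgroups are infinite, simple and finitely presented.*

These groups belong to a larger family. Let $K\subset\mathbb R$ be a number field of degree $n\ge2$. Let $A\subset K$ be a finitely generated subgroup of rank $n$, and put $\Gamma=A^2\subset\mathbb R^2$. Let $\Theta\subset K$ be a finite set containing $0$ and $1$. In this article, a *line* is a line through a point of $\Gamma$ with slope in $\Theta\cup\{\infty\}$, and a *half-plane* is bounded by such a line. A *polygon* is a bounded Boolean combination of half-planes, taken modulo null sets. For a nonempty polygon $P$, let $F(P)$ be the group of bijections of $P$ obtained by cutting it into finitely many polygons and translating each by an element of $\Gamma$. Let $D(P)$ be its commutator subgroup, which is infinite, simple and finitely generated (Proposition 7).

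**Theorem 2.** *For every nonempty polygon $P$, the following are equivalent:*

1. *$D(P)$ is finitely presented;*
2. *$F(P)$ is finitely presented;*
3. *$K=\mathbb Q(\Theta)$.*

Thus the three directions $0,1,\infty$ never suffice, and a suitable fourth one always does. The theorem has the following consequence.

**Corollary 3.** *Let $G$ be generated by finitely many bijective piecewise translations of a bounded polygonal region, where all vertices and translation vectors have algebraic coordinates. Then $G$ embeds in a finitely presented simple group $D(P)$. The same holds for interval exchanges with algebraic lengths.*

The method has a parallel in [Lab1]. There, marker tiles fill whole rows or columns, possibly after a shear. They allow local rules to be rewritten one scale higher, until self-similarity takes care of all remaining scales. We also pass from one scale to the next, for configurations whose letters need not commute. The role of the rows of markers is played by *bars*, the Galois conjugates of lines. A test can be moved along its bar, so tests on crossing bars commute. Zigzags, before and after a shear, then handle parallel bars. This gives one step of desubstitution, and a unit of $K$ repeats it at every scale.

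Several ideas are borrowed. Crossing Ammann bars are a classical way to enforce a slope [Lev, Soc]. Deriving all commutation relations from finitely many goes back to Baumslag [Bau] and Bieri and Strebel [BS]. Partial Boolean algebras are due to Kochen and Specker [KS]. Section 7 is modelled on the centrality of $K_2$ and the finite presentation of Steinberg groups [Mil, KM], and central kernels are controlled by a theorem of Li [Li]. We do not address amenability, and we claim no priority for the bare existence of a finitely presented simple group of polygon exchanges. The contribution is the criterion of Theorem 2, for all fields, slopes and polygons, and its consequences.

### Structure of the article

Section 2 contains the preliminaries. In Part 1, we show that local commutation and local rules imply global ones. In Part 2, we turn this into a finite presentation. In Part 3, we treat slopes in a proper subfield and prove the main results.

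## 2. Preliminaries on bars, full groups and logics

### 2.1. Conjugates and inflation

Write $K\otimes\mathbb R=\mathbb R\times K'$, where $K'$ is the product of the copies of $\mathbb R$ and $\mathbb C$ given by the other embeddings of $K$. The image of $c\in K$ in $K'$ is denoted $c'$. We put $H=K'\times K'$. All norms are maximum norms, and $B$ is the open unit ball of $H$.

The group $A$ is a lattice in $\mathbb R\times K'$, so $\Gamma$ is a lattice in $\mathbb R^2\times H$. By Dirichlet's unit theorem, there is a unit $\beta>1$ with $|\beta'|<1$. After replacing it by a power, we have $\beta A=A$. Every translate of some fixed box meets $A$, and multiplying by powers of $\beta$ gives the following.

**(F)** For every $\varepsilon>0$ there is $R$ such that every product of an open interval and an open ball of $K'$, one of diameter $\varepsilon$ and the other of diameter $R$, contains a point $(c,c')$ with $c\in A$.

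Fix $\delta$ such that, for every $w\in K'$, every open interval of length $\delta/2$ contains some $c\in A$ with $|c'-w|<1/2$. Note also that $\Gamma$ is dense in $\mathbb R^2$ and meets every line in a dense subset of that line.

### 2.2. Bars and polygons

Put $\ell_\infty(z)=z_1$ and $\ell_\theta(z)=z_2-\theta z_1$. The *bar* of the line $\{\ell_i=c\}$, and of the two half-planes that it bounds, is the affine subspace $\{x\in H:\ell_i'(x)=c'\}$. Here $\ell_i'$ is obtained by conjugating the coefficients. Nonparallel lines meet at a point $z\in K^2$, and the bars of all lines through $z$ contain $z'$.

For a bounded open set $Y\subset H$, let $\mathcal P(Y)$ be the Boolean ring of polygons whose sides lie on lines with bars meeting $Y$. These lines form a locally finite family. A *window at* $x\in H$ is an axis-parallel rectangle in $\mathcal P(x+\frac12B)$. For each $x$, every point of the plane is interior to a window at $x$ of diameter at most $\delta$.

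Let $a>0$ be a primitive element of $A$; it can be taken arbitrarily small. We identify the square $X=[0,a]^2$ with the torus $\mathbb R^2/a\mathbb Z^2$, on which $\Lambda=\Gamma/a\mathbb Z^2\cong\mathbb Z^{2n-2}$ acts freely. Let $\mathcal T$ be the Boolean algebra of polygons of this torus. The next lemma is a standard type of argument for projection patterns [FHK].

**Lemma 4.** *The $\mathbb Z[\Gamma]$-module $M$ spanned by the indicator functions of polygons is finitely generated. Hence each $H_k(\Gamma;M)$ is finitely generated, and $\mathcal T$ is generated by the translates of a finite set $\mathcal V$.*

*Proof.* Call *flag* a line together with a point where another line crosses it. The crossing points lie in $\frac1N\Gamma$ for some $N$, so there are finitely many $\Gamma$-orbits of flags. The jump of $f\in M$ across a line is a compactly supported step function on that line. Recording the jumps of these step functions embeds $M$ equivariantly in the free abelian group on the flags. Since $\mathbb Z[\Gamma]$ is Noetherian, $M$ has a resolution by finitely generated free modules. For the last claim, push a finite generating set of $M$ to the torus and let $\mathcal V$ consist of the level sets of the resulting functions. ∎

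### 2.3. Full groups

The group $\Gamma$ acts freely and minimally on the Stone space of the ring of polygons. Let $\mathcal G_P$ be the restriction of the transformation groupoid to $P$. Its unit space is a Cantor set and its topological full group is $F(P)$. Its homology is $H_*(\Gamma;M)$, since restriction to a full clopen set preserves homology [Mat2, §3]. For the square $X$, it is the groupoid of a free minimal $\Lambda$-subshift, by Lemma 4.

A *3-cycle* is an element of order three that permutes three disjoint clopen sets cyclically and fixes the rest. The three sets are its *feet*. A groupoid has *comparison* if a clopen set $U$ can be mapped into a nonempty clopen set $V$ by a compact open bisection whenever $\mu(U)<\mu(V)$ for all invariant probability measures $\mu$. We use the following known results.

**Theorem 5.** *Let $\mathcal G$ be a minimal étale groupoid of germs on a Cantor set.*

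1. [Nek, Theorem 1.1] *The group generated by the 3-cycles is simple.*
2. [CJN] *If $\mathcal G$ comes from a free minimal $\mathbb Z^d$-subshift, the commutator subgroup of its full group is finitely generated.*
3. [Li, Theorems A and B and §6] *If $\mathcal G$ has comparison, there is a connective spectrum $\mathbb K$ with homology $H_*(\mathcal G)$ such that the full group has the homology of $\Omega^\infty_0\mathbb K$, and its commutator subgroup has the homology of the universal cover of $\Omega^\infty_0\mathbb K$.*

**Lemma 6.** *If a polygon $U$ has smaller area than a polygon $V$, then a piecewise translation by $\Gamma$ embeds $U$ in $V$. Consequently, if $P$ contains a translate of $X$, there is a finite partition of $P$ into polygons $P_i$ such that each union $P_I=\bigcup_{i\in I}P_i$ with $|I|\le6$ is carried into that translate by an element of $F(P)$.*

*Proof.* In a fine square grid with vertices in $\Gamma$, fewer squares meet $U$ than are contained in $V$. For the second claim, take pieces of area less than $a^2/12$. Embed $P_I$ in the part of the square outside $P_I$, and exchange it with its image. ∎

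Given such a partition, a 3-cycle is *small* if each of its feet lies in one piece. Subdividing the feet writes every 3-cycle as a product of small ones.

**Proposition 7.** *The group $D(P)$ is generated by 3-cycles and is infinite, simple and finitely generated. The groups $F(P)/D(P)$ and $H_2(D(P))$ are finitely generated.*

*Proof.* The 3-cycles generate an infinite normal subgroup $D_0$, which is simple by Theorem 5(1). Hence $D_0\subset D(P)$.

Let $g\in F(P)$. Cut its support into polygons disjoint from their images. A greedy choice gives a polygon $U$ with $U\cap gU=\varnothing$ and $\operatorname{supp}g=g^{-1}U\cup U\cup gU$. Multiplying $g$ by the involution that exchanges $U$ and $gU$ through $g$ removes at least a third of the support. Such involutions are products of involutions with arbitrarily small supports. Therefore $F(P)$ is generated by elements supported on less than a fifth of the area of $P$. By Lemma 6, two such elements have disjoint supports after one of them is conjugated by a 3-cycle. So $F(P)/D_0$ is abelian and $D_0=D(P)$.

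By Lemma 6, $D(P)$ is generated by finitely many conjugates of a copy of $D(X)$, which is finitely generated by Theorem 5(2). Lemma 6 also gives comparison. The spectrum of Theorem 5(3) has finitely generated homology groups by Lemma 4, hence finitely generated homotopy groups by Serre's theorem. The Hurewicz theorem gives $H_1(F(P))=\pi_1\mathbb K$ and $H_2(D(P))=\pi_2\mathbb K$. ∎

### 2.4. Logics

Consider a partially ordered set with least element $0$, greatest element $1$ and an order-reversing involution $p\mapsto p^\perp$. Write $p\perp q$ if $p\le q^\perp$. Assume:

**(L1)** if $p\perp q$, then $p$ and $q$ have a supremum $p+q$, and $p+q=1$ if and only if $q=p^\perp$.

A *partition* is a finite family of pairwise orthogonal elements with sum $1$. Its partial sums form a Boolean algebra, whose meets $p\wedge q$ are infima in the whole ordered set. A finite family is *compatible* if it consists of partial sums of one partition. Orthogonal elements are compatible, and so are comparable ones.

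**Definition 8.** Such an ordered set is a *logic* if moreover:

**(L2)** every finite family of pairwise compatible elements is compatible.

These are the regular orthomodular posets of [PP]; the idempotents of a ring are an example. The elements below a given $q$ form a logic with unit $q$, with the same orthogonality, compatibility and meets.

A *homomorphism* from a Boolean ring to a logic sends disjoint sets to orthogonal elements and their union to the sum. On a Boolean algebra we also require it to preserve the unit. An assignment $Y_i\mapsto p_i$ on a finite family extends to a homomorphism on the algebra generated if and only if two conditions hold: the $p_i$ are pairwise compatible, and every empty intersection of sets $Y_i$ and complements $Y_i^c$ corresponds to a zero meet.

**Lemma 9.** *Fix $p$ and $q$ in a logic. On the elements compatible with both $p$ and $q$, the relation*
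$$u\to v\quad\Longleftrightarrow\quad (p\wedge u)\perp(q\wedge v^\perp)$$
*is transitive.*

*Proof.* Suppose that $u\to w$ and $w\to v$. Put $t=(p\wedge w)+(q^\perp\wedge w^\perp)$, so that $t^\perp=(p^\perp\wedge w)+(q\wedge w^\perp)$. The element $p\wedge u$ is orthogonal to both terms of $t^\perp$, and $q\wedge v^\perp$ is orthogonal to both terms of $t$. Hence $p\wedge u\le t\le(q\wedge v^\perp)^\perp$. ∎

# Part 1. Desubstituting configurations that commute locally

In Parts 1 and 2 we assume that $K=\mathbb Q(\Theta)$.

## 3. Moving half-planes along their bars

Write $\mathcal P_x=\mathcal P(x+2B)$, and say that a half-plane is *near* $x$ if its bar meets $x+2B$. In Sections 3 and 4, $e$ is a map from $\bigcup_{x\in H}\mathcal P_x$ to a logic whose restriction to each $\mathcal P_x$ is a homomorphism. Our goal is the following statement.

**Proposition 10.** *The restriction of $e$ to any finite family extends to a homomorphism on the ring that the family generates.*

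We first compare polygons whose boundaries are far apart.

**Lemma 11.** *Let $P\in\mathcal P_x$ and $Q\in\mathcal P_y$, and let $P^+$ be the closed neighborhood of $P$ of radius $\delta(|x-y|+2)$. If $P^+\subset Q$, then $e(P)\le e(Q)$. If $P^+\cap Q=\varnothing$, then $e(P)\perp e(Q)$.*

*Proof.* Choose points $x=x_0,\dots,x_k=y$ with steps of length at most $1$ and $k\le|x-y|+1$. Choose $P\subset P_0\subset\dots\subset P_k$, where $P_j$ is a finite union of windows at $x_j$ lying within distance $\delta$ of the preceding polygon. Two consecutive polygons belong to a common ring $\mathcal P_{x_j}$, so $e(P)\le e(P_k)$. Finally $P_k\subset P^+$, and both $P_k$ and $Q$ belong to $\mathcal P_y$. ∎

Fix $t>\max_{\theta\in\Theta}|\theta|$. For each large integer $r$, choose a window $Q_r$ at $0$ whose sides are within $\delta$ of those of $[-r,r]\times[-tr,tr]$, and put $1_r=e(Q_r)$. As $r\to\infty$, a fixed nonvertical line is arbitrarily far from the horizontal sides of $Q_r$, and a fixed vertical line is arbitrarily far from the vertical sides.

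**Lemma 12.** *To each half-plane $h$ and each sufficiently large $r$, one can attach an element $h_r\le1_r$ with the following properties.*

1. *Given finitely many half-planes near a common point $x$, for large $r$ the map $h\mapsto h_r$ extends to a homomorphism from the algebra they generate to the logic below $1_r$. It sends each polygon $P$ of that algebra to $e(P)$.*
2. *If $h_r$ is defined, then $h_r\le h_s$ for all large $s$.*

*Proof.* We will define $h_r=e(h\cap Z)\wedge1_r$, where $h$ is near $x$ and $Z$ is a window at $x$ containing a sufficiently large ball around the origin. The size of this ball depends on $r$ and $x$.

We first show that the choices do not matter. Suppose that $h$ is near $x$ and $y$, with $|x-y|\le1$, and let $Z$ and $\tilde Z$ be large windows at $x$ and $y$. Both $h\cap Z$ and $h\cap\tilde Z$ belong to $\mathcal P_x$. By Lemma 11, the image of their symmetric difference is orthogonal to $1_r$. By (L2), if one of $e(h\cap Z)$ and $e(h\cap\tilde Z)$ is compatible with $1_r$, then so is the other, and the two meets agree. The set of points near which $h$ lies is convex. It therefore remains to prove compatibility for one $x$.

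Suppose that $\partial h=\{\ell_\theta=c\}$ is not vertical, and take the point $x=(0,c')$ of its bar. Divide the segment from $0$ to $x$ by points $x_0=0,\dots,x_k=x$ with steps of length at most $1$. All these points have first coordinate $0$. Hence there are windows $Q^j$ at $x_j$, with $Q^0=Q_r$, which lie between the same vertical lines as $Q_r$ and whose horizontal sides are within $\delta$ of those of $Q_r$.

The symmetric difference of $Q^j$ and $Q^{j+1}$ consists of at most two thin rectangles in $\mathcal P_{x_j}$. For large $r$ they are far from $\partial h$. By Lemma 11, the image of each is below $e(h\cap Z)$ or orthogonal to it. Also $e(Q^k)$ is compatible with $e(h\cap Z)$, since both polygons belong to $\mathcal P_x$. By (L2) and descending induction, every $e(Q^j)$ is compatible with $e(h\cap Z)$. For a vertical line, exchange the two coordinates.

For (1), Lemma 11 gives $e(P)\le1_r\le e(Z)$ when $r$, and then $Z$, are large. By (L2), the map $Y\mapsto e(Y\cap Z)\wedge1_r$ is the required homomorphism. For (2), we have $1_r\le1_s$ for large $s$, and we may use the same $Z$ for $r$ and $s$. ∎

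Part (1) applies to any two nonparallel half-planes, and to half-planes whose boundaries cross at a common point. It also gives $h_r+(h^c)_r=1_r$.

## 4. Ordering parallel half-planes

Write $h\preceq g$ if $h_r\le g_r$ for all large $r$. This relation is transitive and is reversed by complements. We must show that it holds whenever $h\subset g$.

**Lemma 13.** *Let $h\subset g$ be half-planes. Suppose that for every large $r$ there are half-planes $f_0,\dots,f_N$, none parallel to $h$, such that $1_r\le(f_0)_s$ and $1_r\perp(f_N)_s$ for all large $s$. Suppose also that each pair $(f_m,f_{m+1})$ satisfies one of the following:*

- **(a)** *$\partial f_m$, $\partial f_{m+1}$ and $\partial h$ are concurrent, and $h\cap f_m\subset f_{m+1}$;*
- **(b)** *$\partial f_m$, $\partial f_{m+1}$ and $\partial g$ are concurrent, and $g^c\cap f_m\subset f_{m+1}$;*
- **(c)** *$f_m\preceq f_{m+1}$.*

*Then $h\preceq g$.*

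*Proof.* Fix a large $r$, then a large $s$, and work in the logic below $1_s$. Put $p=h_s$, $q=(g^c)_s$ and $u_m=(f_m)_s$. By Lemma 12, each $u_m$ is compatible with $p$ and with $q$. The three cases give respectively
$$p\wedge u_m\le u_{m+1},\qquad q\wedge u_{m+1}^\perp\le u_m^\perp,\qquad u_m\le u_{m+1}.$$
Each implies $u_m\to u_{m+1}$, so $u_0\to u_N$ by Lemma 9. Now $h_r\le p\wedge u_0$ and $(g^c)_r\le q\wedge u_N^\perp$. Hence $h_r\perp(g^c)_r$, that is, $h_r\le g_r$. ∎

For $j\in\{\infty,0,1\}$ we have $\ell_j(\Gamma)=A$. Consider the additive semigroup
$$M_j=\bigl\{d\in A:\ d>0\text{ and }\{\ell_j>c+d\}\preceq\{\ell_j>c\}\text{ for all }c\in A\bigr\}.$$
It is unchanged when $\ell_j$ is replaced by $-\ell_j$. Let $C_j$ be the interior of the convex cone that it spans in $\mathbb R\times K'$.

**Lemma 14.** *The cone $C_j$ contains $(1,0)$. Moreover, let $d\in A\cap C_j$, $c\in A$, $\epsilon=\pm1$ and $f^m=\{\epsilon\ell_j>c+md\}$. For every $r$ there are integers $m_-<0<m_+$ such that $1_r\le(f^{m_-})_s$ and $1_r\perp(f^{m_+})_s$ for all large $s$.*

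*Proof.* By Lemma 12(1), $M_j$ contains every positive $m\in A$ with $|m'|<2$. By (F), the corresponding $m'$ are dense in the ball of radius $2$. So the points $m'/m$ lie in no closed half-space bounded by a hyperplane through $0$, and $(1,0)\in C_j$. By (F) again, every element of $A$ is a sum of elements whose conjugates have norm less than $2$. Hence $A=M_j-M_j$.

We claim that for each $b\in A$ there is $N\ge1$ with $Nd+b\in M_j$. Write $b=m_1-m_2$ with $m_1,m_2\in M_j$. For a small rational $\varepsilon>0$, we have $d-\varepsilon m_2\in C_j$. By Carathéodory's theorem, this element is a positive combination of linearly independent elements of $M_j$, and the coefficients are then rational. So $N(d-\varepsilon m_2)\in M_j$ for some $N\ge1$ with $N\varepsilon\in\mathbb Z$. Adding $(N\varepsilon-1)m_2+m_1$ proves the claim.

Choose $b\in A$ with $|b'|<1$ and $|\ell_j|<b$ on $Q_r$. The half-planes $\{\epsilon\ell_j>\pm b\}$ are near $0$. By Lemma 12(1), for large $s$,
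$$1_r\le\{\epsilon\ell_j>-b\}_s\qquad\text{and}\qquad1_r\perp\{\epsilon\ell_j>b\}_s.\tag{1}$$
The claim provides $m_-<0<m_+$ with $\{\epsilon\ell_j>-b\}\preceq f^{m_-}$ and $f^{m_+}\preceq\{\epsilon\ell_j>b\}$. ∎

**Lemma 15.** *Let $i,j\in\{\infty,0,1\}$ and $k\in\Theta$ be distinct. Let $v_j,v_k\in\Gamma$ have slopes $j$ and $k$, with $\ell_i(v_j)=\ell_i(v_k)=d>0$. If $|\ell_j(v_k)|\in C_j$, then $d\in M_i$.*

*Proof.* Let $h=\{\ell_i>c+d\}$ and $g=\{\ell_i>c\}$. Choose $\gamma_0\in\Gamma\cap\partial g$, and put
$$w=v_j-v_k,\qquad\gamma_{2m}=\gamma_0+mw,\qquad\gamma_{2m+1}=\gamma_{2m}+v_j\qquad(m\in\mathbb Z).$$
These points form a zigzag between $\partial g$ and $\partial h$, with edges of slopes $j$ and $k$ in turn. Let $f_m$ be the half-plane bounded by the line through $\gamma_m$ and $\gamma_{m+1}$, on the side to which $w$ points.

Inside the strip between $\partial g$ and $\partial h$, we have $f_{m+1}\subset f_m$. The two boundaries cross at $\gamma_{m+1}$, so the inclusion is reversed beyond the side of the strip containing that point. Thus each pair $(f_m,f_{m+1})$ satisfies (a) or (b). The half-planes $f_{2m}$ form a progression as in Lemma 14, with difference $|\ell_j(v_k)|$. Lemma 13 gives $h\preceq g$. ∎

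**Lemma 16.** *If $h\subset g$ are half-planes, then $h\preceq g$.*

*Proof.* We first determine the cones. Let $j\in\{0,1\}$ and $\theta\in\Theta\setminus\{j\}$. The case $j=1$ is the case $j=0$ after the shear $(z_1,z_2)\mapsto(z_1,z_2-z_1)$, which preserves $\Gamma$. A vector $v$ of slope $\theta$ satisfies $\ell_j(v)=(\theta-j)\ell_\infty(v)$.

Apply Lemma 15 to the triples $(\infty,j,\theta)$ and $(j,\infty,\theta)$. The condition that the two vectors lie in $\Gamma$ holds after multiplying $d$ by a positive integer. Since $K$ is dense in $K\otimes\mathbb R$ and the cones are open and convex, the two resulting inclusions give
$$C_j=|\theta-j|\,C_\infty.$$
Taking $\theta=1-j$ shows that the three cones are equal, say to $C$.

The set $S=\{w\in K':(1,w)\in C\}$ is a convex neighborhood of $0$. It is invariant under multiplication by $(\lambda'/\lambda)^{\pm1}$ for every nonzero $\lambda$ of the form $\theta$ or $\theta-1$. Let $\sigma:K\to\mathbb C$ be an embedding other than the inclusion. Since $K=\mathbb Q(\Theta)$, some $\theta$ has $\sigma(\theta)\ne\theta$. The circles through the real number $\theta$ with centers $0$ and $1$ meet only at $\theta$. So $|\sigma(\lambda)|\ne|\lambda|$ for $\lambda=\theta$ or $\lambda=\theta-1$, and $S$ contains the whole factor of $K'$ corresponding to $\sigma$. By convexity, $S=K'$.

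Every positive $d\in A$ therefore lies in $C$. Lemma 15 with the vectors $(d,0)$ and $(d,d)$ gives $d\in M_\infty$. With $(0,d)$ and $(d,d)$, it gives $d\in M_0$. This proves the lemma for vertical and horizontal half-planes.

Now let $h=\{\ell_\theta>c+d\}$ and $g=\{\ell_\theta>c\}$, with $\theta>0$ and $d>0$. For $(u,v)\in\Gamma\cap\partial h$, the pair $(\{z_1>u\},\{z_2>v\})$ satisfies (a). For $(u,v)\in\Gamma\cap\partial g$, the pair $(\{z_2>v\},\{z_1>u\})$ satisfies (b). From a point of $\Gamma\cap\partial h$, pass to a point of $\Gamma\cap\partial g$ with slightly smaller ordinate. From there, pass to a point of $\Gamma\cap\partial h$ with slightly smaller abscissa. These passages are steps of type (c). By density, each round can be made to increase the abscissa by at least $d/(2\theta)$.

Take $b$ as in (1) for $j=\infty$. Start at an abscissa below $-b$ and stop at one above $b$. Lemma 13 gives $h\preceq g$. For $\theta<0$, replace $z_1$ by $-z_1$. The opposite half-planes are handled by taking complements. ∎

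*Proof of Proposition 10.* Each polygon of the family is a Boolean combination of half-planes near a common point. Take a finite set of half-planes, closed under complements, containing all those that are used. For large $r$, the elements $h_r$ are pairwise compatible, by Lemmas 12 and 16.

Suppose that some of these open half-planes have empty intersection. By Helly's theorem, this is already the case for two parallel ones or for three pairwise nonparallel ones. In the first case, Lemma 16 shows that the meet is zero. In the second case, if the three boundaries are concurrent, Lemma 12(1) applies. Otherwise the three opposite half-planes meet in an open triangle, which contains a point $\gamma\in\Gamma$. Enlarge the three half-planes until their boundaries pass through $\gamma$. Their intersection is still empty, so Lemmas 12 and 16 again give a zero meet.

Thus, for large $r$, the map $h\mapsto h_r$ extends to a homomorphism. By Lemma 12(1), it agrees with $e$ on the given family. ∎

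## 5. Desubstitution on the torus

Proposition 10 uses large regions of the plane, and these do not fit in a fixed torus. We therefore use it for only one step at each scale.

**Corollary 17.** *For every $R$ there is $\rho\ge R$ with the following property. Let $z\in\mathbb R^2$ and $x\in H$. Let $e$ be a map to a logic, defined on the polygons of $\bigcup_y\mathcal P_y$ contained in the ball of radius $\rho$ around $z$, and a homomorphism for each $y$. Then the restriction of $e$ to the polygons of $\bigcup_{|y-x|\le R}\mathcal P_y$ contained in the ball of radius $R$ around $z$ extends to a homomorphism on the ring they generate.*

*Proof.* Since $\Gamma$ is cocompact in $\mathbb R^2\times H$, we may assume that $(z,x)=(0,0)$ after enlarging $R$. The axioms of a logic and the hypotheses of Proposition 10 are first-order sentences in constants $e(P)$. The conclusion concerns a finite family, so it is one first-order sentence. By Proposition 10 and the compactness theorem, it follows from finitely many of the hypotheses. Choose $\rho$ so that the ball contains all polygons occurring in them. ∎

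For a bounded open set $Y\subset H$, let $\mathcal T(Y)$ consist of those $U\in\mathcal T$ for which every side of the periodic lift of $U$ that meets $[0,a]^2$ lies on a line with bar meeting $Y$. This is a finite Boolean algebra. If $Y$ is convex, so is the set $\{x:U\in\mathcal T(x+Y)\}$.

Translation by $(a,0)$ or $(0,a)$ moves bars by at most $|a'|$. So passing between a polygon of diameter less than $a$ in $[-a,2a]^2$ and its image in the torus requires enlarging $Y$ by at most $2|a'|$, in either direction.

A *local homomorphism of range $Y$* is a map from $\bigcup_x\mathcal T(x+Y)$ to a logic that is a homomorphism on each $\mathcal T(x+Y)$.

**Lemma 18.** *For every integer $C\ge1$ there is $a_0$ with the following property. If $a\ge a_0$ and $|a'|\le1/4$, then every local homomorphism $e$ of range $3B$ agrees on $\bigcup_x\mathcal T(x+B)$ with a local homomorphism of range $CB$.*

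*Proof.* The small windows at $x$ that meet $[0,a]^2$ project to elements of $\mathcal T(x+B)$. So the atoms of this algebra have diameter at most $\delta$. Let $\mathcal S(x,N)$ be the finite set of atoms of the algebras $\mathcal T(y+B)$ with $|y-x|\le N$.

*Step 1: the algebra generated by $\mathcal S(x,C+1)$ contains $\mathcal T(x+CB)$.* Let $U\in\mathcal T(x+CB)$, and let $S$ be an atom of $\mathcal T(x+B)$, lifted so as to meet $[0,a]^2$. Then $U\cap S$ is a Boolean combination of sets $h\cap S$, where the bar of $h$ contains a point $y$ with $|y-x|\le C+1$. Choose a window $Z\supset S$ at $y$ of diameter at most $2\delta$. Then $h\cap S=(h\cap Z)\cap S$, and $h\cap Z$ projects to an element of $\mathcal T(y+B)$.

*Step 2: for $N=C+2$, the restriction of $e$ to $\mathcal S=\mathcal S(x,N)$ extends to a homomorphism $f_x$.* Let $U\in\mathcal T(y+B)$ and $|y-y_1|\le1$. The union $U_1$ of the atoms of $\mathcal T(y_1+B)$ meeting $U$ lies within $\delta$ of $U$, and $e(U)\le e(U_1)$. Repeating this $2N$ times shows that members of $\mathcal S$ at distance more than $2N\delta$ have orthogonal images. Call two members *close* otherwise.

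Fix $S\in\mathcal S$ and a point $z\in[0,a]^2$ of $S$. Take $\rho$ from Corollary 17 for $R=N+(2N+2)\delta$, and assume that $a>2\rho$. The ball of radius $\rho$ around $z$ embeds in the torus. Its polygons in $\mathcal P_y$ project into $\mathcal T(y+3B)$, so $e$ pulls back to them. The members of $\mathcal S$ close to $S$ lift to polygons covered by the conclusion of the corollary. Hence $e$ extends to a homomorphism on the ring they generate. In particular, the images of the members of $\mathcal S$ are pairwise compatible.

Consider an empty intersection in which every member of $\mathcal S$ occurs either as itself or through its complement. If only complements occur, the meet is zero, because $\mathcal S$ contains all atoms of $\mathcal T(x+B)$. Otherwise some $S$ occurs as itself. If a member not close to $S$ also occurs as itself, the meet is zero by orthogonality. If not, the terms close to $S$ already have empty intersection, and the meet is zero by the previous paragraph. This proves Step 2.

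*Step 3.* For $U\in\mathcal T(x+CB)$, assign the value $f_x(U)$. If $|x-y|\le1$, then $f_x$ and $f_y$ agree on $\mathcal S(x,C+1)$, hence on $U$ by Step 1. By convexity, the value does not depend on $x$. This is the required local homomorphism. ∎

**Theorem 19.** *For every $a$ there is a finite algebra $\mathcal T_1$, with $\mathcal V\subset\mathcal T_1\subset\mathcal T$, that has the following property. Let $e$ be a map from $\bigcup_{\lambda\in\Lambda}(\mathcal T_1+\lambda)$ to a logic that is a homomorphism on each $\mathcal T_1+\lambda$. Then $e$ agrees on all translates of $\mathcal V$ with a homomorphism defined on $\mathcal T$.*

*Proof.* Put $B_k=(\beta')^{-k}B$. These sets increase and exhaust $H$. Choose $C$ with $3B_1\subset CB$. Multiplication by $\beta^k$ preserves $\Gamma$ and the set of lines. It maps the torus of side $a$ to the torus of side $\beta^ka$, and it changes the range $B_k$ into $B$. As $k\to\infty$, we have $\beta^ka\to\infty$ and $(\beta^ka)'\to0$. So Lemma 18 shows, for all $k\ge k_0$:

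> Every local homomorphism $e_k$ of range $3B_k$ agrees on $\bigcup_x\mathcal T(x+B_k)$ with a local homomorphism $e_{k+1}$ of range $3B_{k+1}$.

Starting from $e_{k_0}$, the restrictions of the $e_k$ to $\bigcup_x\mathcal T(x+B_k)$ extend one another. Their union is a homomorphism on $\mathcal T=\bigcup_k\mathcal T(B_k)$.

It remains to choose $k_0$ and $\mathcal T_1$. For $\gamma\in\Gamma\cap[-a,a]^2$, we have
$$\mathcal T(Y)+\gamma\subset\mathcal T(Y+\gamma'+2|a'|B).$$
So for large $k_0$, all translates of $\mathcal V$ lie in $\bigcup_x\mathcal T(x+B_{k_0})$. By (F), every $x$ is within bounded distance of such a $\gamma'$. Hence every $\mathcal T(x+3B_{k_0})$ lies in a translate of one finite algebra $\mathcal T_1\supset\mathcal V$. The map $e$ then restricts to the required $e_{k_0}$. ∎

# Part 2. From local rules to relations

## 6. Projections in a group

Let $E$ be the universal central extension of the alternating group on $\{1,\dots,10\}$. It is finite and perfect, its center has order two, and all its central extensions split [Mil, §5]. For a set $I$ of five indices, let $E_I$ be the commutator subgroup of the preimage of $\operatorname{Alt}(I)$. The groups $E_I$ are perfect and generate $E$. For disjoint $I$ and $J$, the groups $E_I$ and $E_J$ commute modulo the center, hence commute by the three subgroups lemma.

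Let $G$ be a group with subgroups $G_I$ such that $[G_I,G_J]=1$ for disjoint $I$ and $J$. A homomorphism $p:E\to G$ is *local* if $p(E_I)\subset G_I$ for all $I$. Fix a local homomorphism $\iota$. A *projection* is a local homomorphism $p$ such that
$$\iota(\alpha)\,p(\eta)\,\iota(\alpha)^{-1}=p(\alpha\eta\alpha^{-1})\qquad(\alpha,\eta\in E).$$
For a projection $p$, the element $p^\perp(\alpha)=\iota(\alpha)p(\alpha)^{-1}$ centralizes $p(E)$. It follows that $p^\perp$ is a homomorphism, that it is a projection, and that $p^{\perp\perp}=p$. Write $p\perp q$ if $p(E)$ and $q(E)$ commute, and $p\le q$ if $p\perp q^\perp$. Thus $p\le q$ means that $q(\alpha)$ acts on $p(E)$ as $\iota(\alpha)$ does.

**Lemma 20.** *The projections form a logic with unit $\iota$, in which sums are pointwise products. For compatible $p$ and $q$,*
$$(p\wedge q)([\alpha,\eta])=[p(\alpha),q(\eta)].\tag{2}$$

*Proof.* The relation $\le$ is reflexive and is reversed by $\perp$. If $p\le q\le p$, then $[q(\alpha),p(\eta)]$ equals both $p([\alpha,\eta])$ and $q([\alpha,\eta])$. Since $E$ is perfect, $p=q$.

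For transitivity, let $p\le q$ and $q\perp r$. Given $I$ and $J$, choose $\alpha\in E$ carrying $I$ to the complement $J^c$ of $J$. Conjugation by $q(\alpha)$ fixes $r(E_J)$ and carries $p(E_I)$ to $p(E_{J^c})$. These commute by locality. Hence $p(E_I)$ and $r(E_J)$ commute, and $p\perp r$.

If $p\perp q$, their pointwise product $pq$ is a projection. It acts on $p(E)$ and $q(E)$ as $\iota$ does, so it is an upper bound of both. If $p,q\le r$, then $r^\perp$ commutes with $pq$. So $pq$ is the supremum, and (L1) holds. Formula (2) follows by writing $p$ and $q$ as products over a common partition.

For (L2), fix a projection $r$. Say that a projection *splits* if it is the sum of one below $r$ and one below $r^\perp$. We claim that if $p=p_1p_2$ and $q=q_1q_2$ split and are compatible, then $s=p\wedge q$ splits.

Let $N_1$ and $N_2$ be generated by the images of the projections below $r$ and below $r^\perp$, respectively. They commute by transitivity, so $N_1\times N_2\to N_1N_2$ is a central extension. By (2),
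$$s([\alpha,\eta])=[p_1(\alpha),q_1(\eta)]\,[p_2(\alpha),q_2(\eta)].$$
Hence $s(E_I)\subset(N_1\cap G_I)(N_2\cap G_I)$ for every $I$. Since central extensions of $E$ split, $s$ lifts to a homomorphism $(s_1,s_2):E\to N_1\times N_2$. The image of $E_I$ lies in $(N_1\cap G_I)\times(N_2\cap G_I)$ modulo the central kernel. As $E_I$ is perfect, it lies in that subgroup itself. So $s_1$ and $s_2$ are local.

Lifts of a homomorphism from a perfect group are unique. Therefore conjugating $(s_1,s_2)$ by $(r(\alpha),r^\perp(\alpha))$ has the same effect as conjugating its argument by $\alpha$. Thus $s_1$ and $s_2$ are projections, with $s_1\le r$ and $s_2\le r^\perp$. This proves the claim.

Now let $r$ be compatible with each member of a compatible family. The members and their complements split, so all atoms of the Boolean algebra that they generate split. The resulting pieces form a partition, and $r$ is the sum of those below it. Property (L2) follows by induction. ∎

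## 7. A finitely presented cover

Write $5X=X\times\{1,\dots,5\}$ and $11X=X\times\{0,\dots,10\}$, viewed as unions of disjoint translates of the square.

**Proposition 21.** *The inclusion $D(5X)\to D(11X)$ factors through a finitely presented group.*

*Proof.* Let $W=\Lambda^{10}\rtimes E$, where $E$ permutes the coordinates. Write $t_i(\lambda)$ for $\lambda$ placed in coordinate $i$, and put $\Delta(\lambda)=t_1(\lambda)\cdots t_{10}(\lambda)$. Take $\mathcal T_1$ from Theorem 19. Let $G$ be generated by $W$ and by the images of homomorphisms $e(U):E\to G$, for $U\in\mathcal T_1$, with the following relations. Here $\iota:E\to W\to G$ is the natural map.

- **(R1)** $e(X)=\iota$. For disjoint $U$ and $V$, the images of $e(U)$ and $e(V)$ commute, and $e(U\cup V)=e(U)e(V)$.
- **(R2)** $\Delta(\lambda)\,e(U)\,\Delta(\lambda)^{-1}=e(U+\lambda)$ whenever $U$ and $U+\lambda$ belong to $\mathcal T_1$.
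- **(R3)** $t_k(\Lambda)$ commutes with $e(U)(E_I)$ whenever $k\notin I$.

For given $U$ and $V$, the set $\{\lambda:U+\lambda=V\}$ is empty or is a coset of a finitely generated group. So finitely many of these relations imply the others, and $G$ is finitely presented.

Define $\pi:G\to F(11X)$ as follows. The element $t_i(\lambda)$ rotates the torus of index $i$ by $\lambda$ and the torus of index $0$ by $-\lambda$. The element $e(U)(\alpha)$ permutes the sets $U\times\{i\}$, for $1\le i\le10$, according to $\alpha$. The relations hold. The image lies in $D(11X)$, because $E$ is perfect and each $\pi(t_i(\lambda))$ is a commutator.

*All polygons lift.* Let $G_I$ be generated by the groups $t_i(\Lambda)$ with $i\in I$ and the groups $e(U)(E_I)$. It is centralized by $t_k(\Lambda)$ for $k\notin I$, and therefore normalized by $\Delta(\Lambda)$. By (R1) and (R3), $[G_I,G_J]=1$ for disjoint $I$ and $J$. So Lemma 20 applies, and conjugation by $\Delta(\lambda)$ is an automorphism of the logic of projections.

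By (R1), $e$ is a homomorphism from $\mathcal T_1$ to this logic. By (R2), it extends equivariantly to the translates of $\mathcal T_1$. Theorem 19 gives a homomorphism $\bar e$ on $\mathcal T$. It is equivariant, because it is so on the translates of $\mathcal V$, which generate $\mathcal T$. For the same reason, and by (2), $\pi(\bar e(U)(\alpha))$ permutes the sets $U\times\{i\}$ according to $\alpha$ for every $U\in\mathcal T$.

Put $I_0=\{1,\dots,5\}$. Let $N\subset G$ be generated by the conjugates of the groups $\bar e(U)(E_{I_0})$, $U\in\mathcal T$, under $\Lambda^{I_0}$. It is perfect, and $\pi(N)\subset D(5X)$. Its image contains the 3-cycles whose feet are translates of each other in three different tori. Every 3-cycle is a product of 3-cycles acting by translations between feet that each lie in one torus. Given three such feet $1,2,3$, add translated feet $4,5$ in two other tori. The cycles $(1\,4\,5)$, $(2\,4\,5)$ and $(3\,4\,5)$ generate a group containing $(1\,2\,3)$. Hence $\pi(N)=D(5X)$.

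*The kernel in $N$ is central.* Put $J=\{6,7,8,9\}$ and $t_J=t_6t_7t_8t_9$. For $i\in I_0$, let $c_i\in E_{J\cup\{i\}}$ be the unique lift of order three of the cycle $(i\,6\,7)$. Define
$$\xi(i,\lambda,U)=t_i(\lambda)\,\bar e(U)(c_i)\,t_i(\lambda)^{-1}=t_J(\lambda)^{-1}\,\bar e(U+\lambda)(c_i)\,t_J(\lambda).$$
The two expressions agree by equivariance and locality. They are multiplicative under disjoint unions in $U$. Conjugation acts on them as follows.

- For $k\in I_0$, the element $t_k(\mu)$ sends $\xi(i,\lambda,U)$ to $\xi(i,\lambda+\mu,U)$ if $k=i$, and fixes it otherwise. This follows from the first expression.
- For $\alpha\in E_{I_0}$, the element $\bar e(V)(\alpha)$ sends it to $\xi(\alpha(i),\lambda,U)$ if $U+\lambda\subset V$, and fixes it if $U+\lambda$ is disjoint from $V$. This follows from the second expression, since $\bar e(V)(\alpha)$ commutes with $t_J(\lambda)$.

Let $g\in N$, written as a word in these elements, and fix $i$, $\lambda$ and $U$. By induction on the length of the word, there is a finite partition of $U$ such that each piece $U'$ satisfies
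$$g\,\xi(i,\lambda,U')\,g^{-1}=\xi(j,\mu,U'),$$
where $\pi(g)(z+\lambda,i)=(z+\mu,j)$ for $z\in U'$. If $\pi(g)=1$, then $j=i$ and $\mu=\lambda$. So $g$ commutes with every $\xi(i,\lambda,U)$. The $c_i$ generate a subgroup of $E$ containing $E_{I_0}$, so the elements $\xi(i,\lambda,U)$ generate a subgroup containing $N$. Thus $N\cap\ker\pi$ is central in $N$.

Since $N$ is perfect, this kernel is a quotient of $H_2(D(5X))$, and it is finitely generated by Proposition 7. The quotient of $G$ by its normal closure is finitely presented, and the inclusion $D(5X)\to D(11X)$ factors through it. ∎

**Proposition 22.** *For every nonempty polygon $P$, the group $D(P)$ is finitely presented.*

*Proof.* Choose $X$ so small that $P$ contains eleven disjoint translates of it, and take a partition $(P_i)$ as in Lemma 6. For $1\le|I|\le6$, the group $D(P_I)$ is conjugate under $F(P)$ to a subgroup of $D(5X)$. By Proposition 21, its inclusion in $D(P)$ factors through a finitely presented group.

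Write the finitely generated group $D(P)$ as a direct limit of finitely presented groups $D_m$ with surjective maps. A homomorphism from a finitely presented group to $D(P)$ lifts to some $D_m$. So for large $m$ the inclusions lift to homomorphisms $s_I:D(P_I)\to D_m$. The groups $D(P_I)$ are finitely generated and together generate $D(P)$. After increasing $m$, we may therefore assume that $s_J$ extends $s_I$ whenever $I\subset J$, and that the images of the $s_I$ generate $D_m$. In particular, $D_m$ is perfect.

Every small 3-cycle $c$ now has a well-defined lift $\hat c=s_I(c)$, and these lifts generate $D_m$. Two small 3-cycles involve at most six pieces. Hence, if $b$, $c$ and $bcb^{-1}$ are small, then $\hat b\,\hat c\,\hat b^{-1}$ is the lift of $bcb^{-1}$.

Let $g=\hat b_1\cdots\hat b_k$ map to the identity of $D(P)$, and let $c$ be small. Subdivide the feet of $c$ to write it as a product of 3-cycles whose conjugates by all the products $b_j\cdots b_k$ are small. Then $g$ commutes with the lift of each factor, and so with $\hat c$. The kernel of $D_m\to D(P)$ is therefore central. It is a quotient of $H_2(D(P))$, so it is finitely generated. ∎

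# Part 3. The converse and the examples

## 8. Slopes in a proper subfield

As in [Mat1], finite presentation fails because the system can be perturbed.

**Proposition 23.** *If $K_0=\mathbb Q(\Theta)$ is a proper subfield of $K$, then neither $D(P)$ nor $F(P)$ is finitely presented.*

*Proof.* Let $G$ be one of the two groups and suppose that it is finitely presented. Choose two disjoint translates of a square $X$ in $P$. For $\gamma\in\Gamma$, let $\tau(\gamma)\in D(P)$ rotate the first by $\gamma$ and the second by $-\gamma$. Choose generators $\gamma_1,\dots,\gamma_k$ of $\Gamma$ in $(0,a)^2$, and a finite presentation of $G$ whose generators include the $\tau(\gamma_i)$.

For a $K_0$-linear map $\psi:K\to\mathbb R$, replace each half-plane $\{\pm\ell_i>c\}$ by $\{\pm\ell_i>\psi(c)\}$, and each vector $\gamma$ by $\psi(\gamma)$, taken coordinatewise. This operation commutes with translation, because the forms $\ell_i$ have coefficients in $K_0$.

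By Fourier-Motzkin elimination, whether a given finite intersection of open half-planes is empty depends only on the signs of finitely many $K_0$-linear combinations of their constants. These signs, including zero, are preserved when $\psi$ is close to the inclusion. The facts that the generators are bijections of $P$ and satisfy the relations amount to the emptiness of finitely many such intersections. So for $\psi$ close to the inclusion, we obtain a homomorphism $\rho$ from $G$ to the piecewise translations of the perturbed region. It sends each $\tau(\gamma_i)$, and hence each $\tau(\gamma)$, to the rotation by $\pm\psi(\gamma)$ of two squares of side $\psi(a)>0$. Moreover, $\rho(\tau(\gamma_1))\ne1$.

We may choose $\psi$ with rational values on a $K_0$-basis of $K$. It then takes values in $K_0$, so $\psi(\gamma)=0$ for some nonzero $\gamma\in\Gamma$. Since $\psi(a)\ne0$, we have $\gamma\notin a\mathbb Z^2$, and $\tau(\gamma)$ is a nontrivial element of $\ker\rho$. Thus $\rho$ is neither trivial nor injective on the simple group $D(P)$, a contradiction. ∎

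## 9. Proofs of the main results

*Proof of Theorem 2.* Proposition 22 shows that (3) implies (1). Since $F(P)/D(P)$ is a finitely generated abelian group, (1) implies (2). Proposition 23 shows that (2) implies (3). ∎

*Proof of Theorem 1.* Let $\varphi$ be the golden mean and $\zeta=e^{2\pi i/5}$. By Proposition 7 and Theorem 2, it is enough to identify each group with some $F(P)$, where $A=\mathbb Z[\varphi]$ and $\Theta$ contains an irrational number.

By de Bruijn's parametrization [dB], in the form used in [CJN], the space of Penrose rhombus tilings with a marked vertex is a disjoint union of four pentagons, cut along the lines through $(1-\zeta)\mathbb Z[\zeta]$ with directions $(1-\zeta)\zeta^j$. The sides of the pentagons lie on these lines, and moving the marked vertex corresponds to translating by $(1-\zeta)\mathbb Z[\zeta]$. Divide by $1-\zeta$ and use the basis $(1,\zeta)$. Then $\Gamma=\mathbb Z[\varphi]^2$. The identities
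$$\zeta^2=-1+\varphi^{-1}\zeta,\qquad-\varphi\zeta^3=1+\zeta,\qquad\zeta^4=\varphi^{-1}-\zeta$$
give $\Theta=\{0,1,-\varphi^{-1},-\varphi\}$.

By [Lab2, Lab3], $X_0$ is the coding of the action of $\mathbb Z^2$ by translation on $\mathbb R^2/\langle(\varphi,0),(1,\varphi+3)\rangle$ through a polygonal partition. The vertices of the partition lie in $\mathbb Z[\varphi]^2$, the slopes of its edges are exactly $0$, $\infty$, $\varphi$ and $\varphi^2$, and its translates generate partitions of arbitrarily small mesh. Since $\Gamma=\mathbb Z[\varphi]^2$ is dense in each line, every line coincides near each of its points with an edge of a translated atom. So the translated atoms generate all polygons of the torus. The full group of $X_0$ is therefore $F([0,\varphi]\times[0,\varphi+3])$. Dividing the second coordinate by the unit $\varphi$ gives $\Theta=\{0,1,\varphi\}$.

Finally, [Lab1] joins $\Omega_{\mathcal U}$ to $X_0$ by conjugacies, a shear conjugacy, and recognizable morphisms that are onto up to a shift. The first two kinds of maps are isomorphisms of groupoids. For a morphism $\omega$ of the third kind, uniqueness of centered representations shows that its image is clopen and that $\omega$ identifies the groupoid of its domain with the restriction to this image. So the full group of $\Omega_{\mathcal U}$ is $F(P)$ for a polygon $P$ inside the previous rectangle. ∎

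*Proof of Corollary 3.* Choose $K\ne\mathbb Q$ and $A$ containing all the coordinates. Let $\Theta$ contain $0$, $1$, the finite slopes of all sides and a primitive element of $K$. Then $G\subset F(Q)$ for a polygon $Q$.

Let $N$ be the order of the torsion subgroup of $G/[G,G]$. Let $h_1,\dots,h_k\in G$ represent a basis of the quotient by this torsion, with coordinate homomorphisms $n_i:G\to\mathbb Z$. Let $P$ be a union of $N+k$ disjoint translates of $Q$. The map
$$g\longmapsto\bigl(g,\dots,g,\ h_1^{-Nn_1(g)},\dots,h_k^{-Nn_k(g)}\bigr),$$
with $N$ copies of $g$, is an injective homomorphism $G\to F(P)$. The copies of $Q$ are permuted by $F(P)$, and the product of the entries lies in $[G,G]$. So the image lies in $D(P)$, which is finitely presented by Theorem 2. For interval exchanges, take the product of the interval with $[0,1]$. ∎
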